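\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}~}
\newcommand{\St}{\mathrm{St}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\rist}{\mathrm{rist}}
\newcommand{\Rel}{\mathrm{Rel}}

\title[Hilbert's tenth problem for the Grigorchuk group]{Regular branch actions: prime quotients, counter machines and Hilbert's tenth problem for the Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Diophantine problem in the first Grigorchuk group is undecidable, already for one equation in one unknown. The same holds for every finitely generated regular branch group and for the Basilica group.

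Firstly, we show that a finitely generated branching subgroup $K$ has a prime quotient compatible with its self-similarity, and that three conjugating elements suffice to arrange arbitrarily many shrinking copies of $K$ so that they commute.

Secondly, we use these copies to encode the runs of a counter machine in a fixed number of equations. It follows that the Diophantine problem is undecidable in every finitely generated group containing $K$. The argument also covers every finitely generated group containing Thompson's group $F$.

Lastly, we use the action on the tree to replace our systems by single equations in one unknown. As an application, we obtain such an equation which is solvable in every finite quotient of the Grigorchuk group but not in the group itself.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a regular rooted tree of finite degree $d\ge 2$, whose vertices we regard as words over an alphabet with $d$ letters. For $v\in T$ and $g\in \Aut T$, let $v*g$ be the automorphism which sends each vertex $vu$ to $vu^g$ and fixes all other vertices. We call a subgroup $K\le \Aut T$ \textit{branching} if $K\ne 1$ and $v*K\le K$ for every $v\in T$. A self-similar level-transitive group is \textit{weakly regular branch} if it contains a branching subgroup, and \textit{regular branch} if it contains one of finite index. The best known regular branch group is the \textit{first Grigorchuk group} $\mathcal G$, a finitely generated infinite $2$-group \cite{GrigorchukBurnside}. We refer to \cite{BGS,GrigorchukJI} for the general theory.

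An \textit{equation} in a group $G$ has the form $W=1$, where $W$ is a group word in some unknowns and some elements of $G$, called \textit{coefficients}. For $G$ finitely generated, the \textit{Diophantine problem} in $G$ is to decide whether a given finite system of equations has a solution in $G$, the coefficients being given as words in the generators. This is Hilbert's tenth problem for $G$. It is decidable in free groups by Makanin \cite{Makanin} and in hyperbolic groups by Dahmani and Guirardel \cite{DG}. It is undecidable in certain nilpotent groups by Roman'kov (see \cite{Romankov}), in $\mathbb Z\wr\mathbb Z$ by Dong \cite{Dong} and in Thompson's group $F$ by Elliott and Levine \cite{EL}.

The known results on equations in $\mathcal G$ are positive. Its word problem is decidable, and so is its conjugacy problem, by Leonov \cite{Leonov} and Rozhkov \cite{Rozhkov}. Lysenok, Miasnikov and Ushakov \cite{LMU} gave an algorithm for all \textit{quadratic} equations, those in which each unknown occurs twice; see also the work of Bartholdi, Groth and Lysenok \cite{BGL}. This left the general case.

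\begin{Question}
\label{Question: main}
Is the Diophantine problem in the first Grigorchuk group decidable?
\end{Question}

As far as we know, Question \ref{Question: main} has remained open, as have its analogues for the Gupta-Sidki groups and the Basilica group. There are automaton groups \cite{SV} and branch groups \cite{BS} with undecidable conjugacy problem, but they were built for that purpose. The negative results of Roman'kov, Dong, Elliott and Levine encode integers by elements of infinite order, and $\mathcal G$ has none. We shall answer Question~\ref{Question: main} in the negative.

Our starting point is the work of Fariña-Asategui \cite{FA} on the structure graph of a weakly branch group, which builds on that of Wilson \cite{Wilson}. Its main idea is that vertices can be replaced by \textit{basal} subgroups, whose finitely many distinct conjugates generate their direct product. An element moves a vertex precisely when the corresponding basal subgroup commutes with its conjugate, and a double commutator argument ties every basal subgroup to a rigid vertex stabilizer. In this way the structure graph becomes first-order definable \cite[Theorem 2]{FA}. The formulas involved use universal quantifiers and inequations, and neither is available in the Diophantine problem. In particular, we cannot ask that an unknown be non-trivial.

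We shall use the same two facts in a positive form. Vertices will be represented by generating tuples of copies $v*K$ of a branching subgroup, and their relative position will be tested by commutation. Instead of asking that a tuple be non-trivial, we keep track of a \textit{prime} quotient of the group it generates, that is, a non-trivial quotient in which no two non-trivial normal subgroups commute. This quotient comes from the double commutator argument and is constructed in Section \ref{section: prime}.

A long computation needs many commuting copies of $K$, whereas a system has only boundedly many unknowns with which to move them around. We overcome this in Section \ref{section: walks} by means of covers of Schreier graphs. The outcome of these two sections is recorded in an abstract condition, which we call property (R); see Definition~\ref{definition: R}.

\begin{Theorem}
\label{Theorem: R}
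Every finitely generated branching subgroup of $\Aut T$ has property $\mathrm{(R)}$. So does Thompson's group $F$.
\end{Theorem}

In Section \ref{section: systems}, we show that property (R) implies undecidability in a form which is inherited by all overgroups.

\begin{Theorem}
\label{Theorem: systems}
Let $K$ be a group with property $\mathrm{(R)}$. There is a computable sequence $\{\Sigma_n\}_{n\ge 0}$ of finite systems of equations with coefficients in $K$, differing only in their coefficients, such that no recursive set $S\subseteq \mathbb N$ satisfies both of the following:
\begin{enumerate}[\normalfont(i)]
\item if $\Sigma_n$ has a solution in $K$, then $n\in S$;
\item if $n\in S$, then $\Sigma_n$ has a solution in some group containing $K$.
\end{enumerate}
In particular, the Diophantine problem is undecidable in every finitely generated group containing $K$.
\end{Theorem}

Theorems \ref{Theorem: R} and \ref{Theorem: systems} settle Question \ref{Question: main}. They apply equally to any finitely generated group containing $\mathcal G$, such as Röver's simple group \cite{Rover}. They also extend the theorem of Elliott and Levine from $F$ to all its finitely generated overgroups, including the two simple groups of Thompson.

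In Section \ref{section: one unknown}, we return to the tree and show that one equation and one unknown are enough.

\begin{Theorem}
\label{Theorem: one unknown}
Let $K\le G\le \Aut T$, where $K$ is finitely generated and branching. No algorithm decides whether a given equation in one unknown, with coefficients in $K$, has a solution in $G$.
\end{Theorem}

Theorem \ref{Theorem: one unknown} covers every finitely generated regular branch group, since a subgroup of finite index is again finitely generated. Besides $\mathcal G$, examples include the Gupta-Sidki groups and all GGS-groups on the $p$-adic tree, $p$ an odd prime, with non-constant defining vector \cite{FZ}. It also covers the Basilica group, whose commutator subgroup is branching \cite{GZ} and finitely generated \cite{Francoeur}. For $\mathcal G$ we obtain the following.

\begin{Corollary}
\label{Corollary: Grigorchuk}
Consider equations in one unknown with coefficients in $\mathcal G$.
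\begin{enumerate}[\normalfont(i)]
\item It is undecidable whether such an equation has a solution in $\mathcal G$.
\item It is undecidable whether it has a solution in every finite quotient of $\mathcal G$.
\item Some such equation has a solution in every finite quotient of $\mathcal G$ but has none in $\mathcal G$.
\end{enumerate}
\end{Corollary}

Several of our tools have a history. Prime groups are close to the domains of Baumslag, Myasnikov and Remeslennikov \cite{BMR}. Expressing self-similarity by a substitution goes back to Lysenok \cite{Lysenok}. Counter machines were used in group theory by Slobodskoi \cite{Slobodskoi} and Kharlampovich; see \cite{KMS}. The modification of elements in Section \ref{section: walks} is in the spirit of Abért's proof that weakly branch groups satisfy no law \cite{Abert}.

Our method needs a single substitution which works at every level of the tree, so it does not answer the following question.

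\begin{Question}
Is the Diophantine problem undecidable in every finitely generated weakly branch group?
\end{Question}

\subsection*{\textit{\textmd{Notation}}}
Groups act on the right, $g^h:=h^{-1}gh$ and $[g,h]:=g^{-1}g^h$. For $K\le \Aut T$, we write $\st_K(v)$ for the stabilizer of $v$, and $\rist_K(v)$ for the subgroup of elements moving only descendants of $v$. The pointwise stabilizer of level $n$ in $\Aut T$ is $\St(n)$. The section $g|_v$ is defined by $(vu)^g=v^gu^{g|_v}$. Two vertices are \textit{incomparable} if neither is a prefix of the other; in that case their rigid stabilizers commute. Tuples are written in bold, and their products, conjugates and homomorphic images are taken entry by entry. We let $0\in\mathbb N$.

\section{Prime quotients of branching subgroups}
\label{section: prime}

In this section, we explain how prime quotients behave under products of commuting tuples. We then define property (R) and verify its first two conditions for branching subgroups.

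\subsection{Prime normal subgroups}

A proper normal subgroup $P$ of a group $K$ is \textit{prime} if, for normal subgroups $M_1$ and $M_2$ of $K$, the inclusion $[M_1,M_2]\le P$ implies $M_1\le P$ or $M_2\le P$. This depends only on $K/P$, so preimages of prime subgroups under epimorphisms are prime. If $P$ is prime, then $K/P$ has trivial center, and in particular it is not abelian. Moreover, if $P$ contains a finite intersection of normal subgroups, then it contains one of them, because $[M_1,M_2]\le M_1\cap M_2$.

Let $\mathbb F_k$ be the free group of rank $k$. For a $k$-tuple $\mathbf x$ in any group, put
$$\Rel(\mathbf x):=\{f\in \mathbb F_k\mid f(\mathbf x)=1\}.$$
Two tuples \textit{commute} if every entry of one commutes with every entry of the other. If $\mathbf x_1,\dotsc,\mathbf x_m$ are pairwise commuting $k$-tuples, then
\begin{equation}
\label{equation: words}
f(\mathbf x_1\dotsb\mathbf x_m)=f(\mathbf x_1)\dotsb f(\mathbf x_m)\quad\text{for all }f\in \mathbb F_k.
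\end{equation}

\begin{lemma}
\label{lemma: products}
Let $P$ be a prime normal subgroup of $\mathbb F_k$ and let $\mathbf x$ be the product of pairwise commuting $k$-tuples $\mathbf x_1,\dotsc,\mathbf x_m$, where $m\ge 0$. Then $\Rel(\mathbf x)\le P$ if and only if $\Rel(\mathbf x_j)\le P$ for some $j$.
\end{lemma}
\begin{proof}
If $m=0$, then $\Rel(\mathbf x)=\mathbb F_k$ and both conditions fail. Let $m\ge 1$. By \eqref{equation: words} we have $\bigcap_j\Rel(\mathbf x_j)\le \Rel(\mathbf x)$, which gives the direct implication.

Conversely, suppose that $\Rel(\mathbf x_j)\le P$ and let $f\in\Rel(\mathbf x)$. By \eqref{equation: words}, the element $f(\mathbf x_j)$ lies in the subgroup generated by the other tuples, so it commutes with the entries of $\mathbf x_j$. Hence $[f,\mathbb F_k]\le \Rel(\mathbf x_j)\le P$. Since $\mathbb F_k/P$ has trivial center, we get $f\in P$.
\end{proof}

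\begin{definition}[Property (R)]
\label{definition: R}
A group $K$ has \textit{property} (R) if it is finitely generated and there are an endomorphism $\sigma$ of $K$, a prime normal subgroup $N$ and an element $t\in K$ such that:
\begin{enumerate}
\item[(R1)] $\sigma^{-1}(N)\le N$;
\item[(R2)] $[\sigma(K),\sigma(K)^t]=1$;
\item[(R3)] for every $L\ge 0$, there are $g_1,g_2,g_3\in K$ and $s_0,\dotsc,s_{L-1}\in\{\pm1,\pm2,\pm3\}$ such that the subgroups
$$\sigma^{j+1}(K)^{h_j},\qquad 0\le j\le L,$$
commute pairwise, where $g_{-i}:=g_i^{-1}$, $h_0:=1$ and $h_{j+1}:=h_jg_{s_j}$.
\end{enumerate}
\end{definition}

\subsection{Branching subgroups}

The next two lemmata are standard, and we include their short proofs.

\begin{lemma}
\label{lemma: branching}
Let $K\le \Aut T$ be branching. Then:
\begin{enumerate}[\normalfont(i)]
\item the centralizer of $K$ in $\Aut T$ is trivial;
\item every term of the derived series of $K$ is branching, and hence non-trivial;
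\item the orbits of cyclic subgroups of $K$ on $T$ have unbounded length.
\end{enumerate}
\end{lemma}
\begin{proof}
If $g$ moves $v$, then $(v*K)^g$ moves only descendants of $v^g$, so $g$ does not centralize $v*K\le K$. This proves (i). In particular $K'\ne 1$, and $v*K'=(v*K)'\le K'$, so (ii) follows by induction.

For (iii), suppose that the orbit of $u$ under $a\in K$ has length $\ell$. For $k\in K$, the element $b:=(u*k)a$ has the same orbit through $u$, and $b^\ell|_u=k\cdot a^\ell|_u$. We may choose $k$ so that this section is non-trivial. Then $b$ has an orbit of length at least $2\ell$.
\end{proof}

The following is the double commutator argument from the proof of \cite[Lemma~2.4]{FA}; see also \cite{GrigorchukJI}.

\begin{lemma}
\label{lemma: double commutator}
If a normal subgroup $M$ of $K\le \Aut T$ moves a vertex $v$, then $\rist_K(v)'\le M$.
\end{lemma}
\begin{proof}
Let $b\in M$ move $v$ and let $g,h\in\rist_K(v)$. The element $(g^{-1})^b\in\rist_K(v^b)$ commutes with $g$ and $h$. Hence $[g,h]=[g(g^{-1})^b,h]=[[g^{-1},b],h]\in M$.
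\end{proof}

\subsection{The prime quotient}
\label{subsection: setup}

Fix a branching subgroup $K$. By Lemma \ref{lemma: branching}(ii), the subgroup $K''$ moves some vertex $w_0$, and hence it moves $w:=w_0w_0$. The $K$-orbit of $w$ has at least four elements. Indeed, applying $w_0*K$ we find two of them below $w_0$, and so there are two more below any other vertex in the orbit of $w_0$.

We delete from $T$ all levels which are not multiples of the level of $w$. The resulting tree is regular, and $K$ acts on it faithfully as a branching subgroup. Since property (R) does not refer to the tree, we shall assume until the end of Section \ref{section: walks} that $w$ is a letter.

Let $\xi$ be the infinite path $www\dotsb$. Define $\sigma(k):=w*k$ for $k\in K$, let $N$ be the kernel of the action of $K$ on the orbit of $\xi$, and let $t\in K$ be an element moving $w$.

\begin{proposition}
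\label{proposition: prime}
The subgroup $N$ is prime, and $\mathrm{(R1)}$ and $\mathrm{(R2)}$ hold.
\end{proposition}
\begin{proof}
As $t\notin N$, the subgroup $N$ is proper. Let $M_1$ and $M_2$ be normal subgroups of $K$ not contained in $N$. Each moves a point in the orbit of $\xi$, so by normality each moves $\xi$. Thus both move the vertex $w^n$ for some $n$. By Lemma \ref{lemma: double commutator}, both contain $\rist_K(w^n)'\ge \sigma^n(K')$. Therefore $[M_1,M_2]$ contains $\sigma^n(K'')$, which moves $w^{n+1}$. Hence $[M_1,M_2]\not\le N$, and $N$ is prime.

If $k\notin N$, then $k$ moves $\xi^g$ for some $g\in K$. Then $\sigma(k)$ moves $w(\xi^g)=\xi^{\sigma(g)}$, so $\sigma(k)\notin N$. This is (R1). Lastly, (R2) holds because $\sigma(K)\le\rist_K(w)$ and $\sigma(K)^t\le \rist_K(w^t)$.
\end{proof}

\section{Commuting copies along a walk}
\label{section: walks}

The aim of this section is to establish (R3) and so prove Theorem \ref{Theorem: R}. We keep the notation of Section \ref{subsection: setup}. As $\sigma^{j+1}(K)^{h_j}$ lies in the rigid stabilizer of
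\begin{equation}
\label{equation: uj}
u_j:=(w^{j+1})^{h_j},
\end{equation}
it suffices to make the vertices $u_j$ pairwise incomparable. Thus we look for a walk which, after time $j$, never returns to the vertex of level $j+1$ that it occupied at that time.

\subsection{Schreier graphs}

For $\mathbf g=(g_1,g_2,g_3)\in K^3$, let $\Gamma_n(\mathbf g)$ be the graph on the $n$th level of $T$ with an edge $(y,i)$ from $y$ to $y^{g_i}$ for each vertex $y$ and each $1\le i\le 3$. Loops and multiple edges are allowed. Paths may cross edges in either direction, and every path spells an element of $K$. Sending a vertex to its parent defines a covering map $\Gamma_{n+1}(\mathbf g)\to\Gamma_n(\mathbf g)$. By path lifting, a closed path at $v$ permutes the children of $v$, and it does so as the element of $\st_K(v)$ that it spells.

The \textit{rank} of a finite connected graph with $V$ vertices and $E$ edges is $E-V+1$. It does not increase on passing to a connected subgraph, and it is preserved by collapsing a subtree to a point.

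\begin{lemma}
\label{lemma: modification}
Let $\gamma$ be a closed path at $v$ in $\Gamma_n(\mathbf g)$ which crosses an edge $e$ exactly once, and does so in the positive direction. Let $\mu$ be the element spelled by $\gamma$ and let $r\in\rist_K(v)$. Then $\mathbf g$ can be replaced by another triple in $K^3$ so that:
\begin{enumerate}[\normalfont(i)]
\item the graph $\Gamma_n$ is unchanged, and so are the edges of $\Gamma_{n+1}$ not lying over $e$;
\item the path $\gamma$ now permutes the children of $v$ as $r\mu$ does.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $e=(y,i)$ and $\mu=pg_iq$, where $p$ and $q$ are spelled by the parts of $\gamma$ before and after $e$. Then $r^p\in\rist_K(y)$, so replacing $g_i$ by $r^pg_i$ gives (i). The lifts of those two parts of $\gamma$ are unchanged. Hence $\gamma$ now acts as $pr^pg_iq=r\mu$.
\end{proof}

\subsection{Construction of the walk}

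At each stage we keep a subgraph in which the walk is free to continue.

\begin{proposition}
\label{proposition: walk}
For every $n\ge 0$ there are $\mathbf g\in K^3$, indices $s_0,\dotsc,s_{n-1}\in\{\pm1,\pm2,\pm3\}$ and a connected subgraph $C$ of $\Gamma_n(\mathbf g)$ of rank at least $3$ such that, with $h_j$ as in $\mathrm{(R3)}$ and $u_j$ as in \eqref{equation: uj}:
\begin{enumerate}[\normalfont(a)]
\item the vertices $u_0,\dotsc,u_{n-1}$ are pairwise incomparable;
\item none of $u_0,\dotsc,u_{n-1}$ is a prefix of a vertex of $C$;
\item the vertex $v:=(w^n)^{h_n}$ belongs to $C$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $n=0$, take any $\mathbf g$ and let $C=\Gamma_0(\mathbf g)$, which consists of three loops at the root. Suppose that the data have been constructed for $n$. After discarding edges, we may assume that $C$ consists of a spanning tree $\Theta$ and three further edges $e_1,e_2,e_3$. Let $\gamma_i$ be a closed path at $v$ which crosses $e_i$ once, positively, and otherwise stays in $\Theta$. Put $y_0:=u_n=(w^{n+1})^{h_n}$, which is a child of $v$.

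We shall apply Lemma \ref{lemma: modification} to the edges $e_i$. This does not change $u_0,\dotsc,u_{n-1}$, which lie at levels at most $n$. We claim that it does not change $u_n$ either. Consider the path in $\Gamma_n$ which starts at $w^n$ and follows $s_0,\dotsc,s_{n-1}$. For $j<n$, its $j$th vertex $(w^n)^{h_j}$ has $u_j$ as a prefix, so it is not in $C$ by (b). Hence no edge of this path is in $C$. Its lift starting at $w^{n+1}$, which ends at $u_n$, is therefore unchanged.

As $\rist_K(v)\ge \sigma^n(K)^{h_n}$, the orbit of $y_0$ under $\rist_K(v)$ has at least four elements. Since $\rist_K(v)$ is normal in $\st_K(v)$, the same is true of every vertex in the $\st_K(v)$-orbit of $y_0$. Thus, applying Lemma \ref{lemma: modification} to $\gamma_i$ and $e_i$ for $i=1,2,3$ in turn, we can arrange that $\gamma_i$ sends $y_{i-1}$ to a vertex
$$y_i\notin\{y_0,\dotsc,y_{i-1}\}.$$
Indeed, at each step at least four images are available and at most three are forbidden. Each modification preserves the permutations induced by the other two closed paths.

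Let $D$ be the connected component containing $y_0$ of the preimage of $C$ in $\Gamma_{n+1}$. Collapse each lift of $\Theta$ in $D$ to a point, which we name after the child of $v$ that it contains. We obtain a connected graph $\overline D$ in which every vertex has valency $6$. Remove $y_0$ and its incident edges from $\overline D$, and let $Y$ be the component containing $y_1$. It also contains $y_2$ and $y_3$, so it has $V\ge 3$ vertices. At most six edges of $\overline D$ leave $Y$, as they all go to $y_0$. Hence $Y$ has at least $(6V-6)/2$ edges, and its rank is at least
$$(3V-3)-V+1=2V-2\ge 4.$$

The preimage of $Y$ in $D$ is connected, has the same rank as $Y$ and avoids $y_0$. Let $C'$ be the component of $D\setminus\{y_0\}$ containing it. Then $C'$ has rank at least $4$. As $D$ is connected, $C'$ contains a neighbor of $y_0$, which we write as $y_0^{g_{s_n}}$. This defines $s_n$.

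It remains to check (a)--(c) for $n+1$ and $C'$. The vertex $u_n$ is a child of $v\in C$, so by (b) it is incomparable with $u_0,\dotsc,u_{n-1}$. The vertices of $C'$ are children of vertices of $C$ and differ from $u_n$, so none of $u_0,\dotsc,u_n$ is a prefix of one of them. Lastly, $(w^{n+1})^{h_{n+1}}=y_0^{g_{s_n}}\in C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: R}]
For a finitely generated branching subgroup, Proposition \ref{proposition: prime} gives (R1) and (R2), and Proposition \ref{proposition: walk}(a) with $n=L+1$ gives (R3).

Now consider Thompson's group $F$ acting on $[0,1]$. Every non-trivial normal subgroup of $F$ contains $F'$, which is a non-abelian simple group \cite[Theorems 4.3 and 4.5]{CFP}. Thus $N:=1$ is prime. Let $\sigma$ be the injective endomorphism which rescales an element of $F$ to the interval $J:=[1/4,1/2]$, and let $t\in F$ act as $x\mapsto x/2$ on $[0,1/2]$. The images of $J$ under the non-negative powers of $t$ have disjoint interiors. Hence (R1)--(R3) hold, with $g_1=g_2=g_3=t$ and all $s_j=1$.
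\end{proof}

\section{Undecidability: systems of equations}
\label{section: systems}

In this section, we prove Theorem \ref{Theorem: systems}. We fix a group $K$ with property (R), together with $\sigma$, $N$ and $t$ as in Definition \ref{definition: R} and a generating tuple $\mathbf k=(k_1,\dotsc,k_r)$.

\subsection{Counter machines}

A \textit{two-counter machine} has a finite set of states, including an initial state $q_0$ and two halting states $q_+$ and $q_-$, these three being distinct. For each non-halting state $q$ and each $\varepsilon\in\{0,1\}^2$, it has exactly one \textit{instruction}
$$I=(q,\varepsilon,\delta,q'),$$
where $q'$ is a state and $\delta\in\{-1,0,1\}^2$ satisfies $\delta_i\ge 0$ whenever $\varepsilon_i=0$. We say that $I$ \textit{leaves} $q$ and \textit{enters} $q'$.

For $m=(m_1,m_2)\in\mathbb N^2$, put $\varepsilon(m):=(\min\{m_1,1\},\min\{m_2,1\})$. In the configuration $(q,m)$, the machine applies the instruction $(q,\varepsilon(m),\delta,q')$ and passes to $(q',m+\delta)$. It \textit{accepts} $n\in\mathbb N$ if the run starting at $(q_0,(n,0))$ reaches $q_+$, and it \textit{rejects} $n$ if this run reaches $q_-$.

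By a theorem of Minsky \cite[Chapter 14]{Minsky}, for every partial recursive function $f$ there is a two-counter machine which, started with counters $(2^n,0)$, halts with counters $(2^{f(n)},0)$ whenever $f(n)$ is defined. Apply this to a $\{0,1\}$-valued $f$ with no total recursive extension, and add instructions which accept if the result is $2^0$ and reject if it is $2^1$. We obtain a machine $\mathcal M$ with the following property:
\begin{enumerate}
\item[$(*)$] no recursive set contains all the accepted numbers and none of the rejected ones.
\end{enumerate}
We fix $\mathcal M$ for the rest of the section.

\subsection{Encoding the counters}

We write $3r$-tuples as $\mathbf x=(\mathbf x^0,\mathbf x^1,\mathbf x^2)$, where $\mathbf x^i=(x^i_1,\dotsc,x^i_r)$. For $m\in\mathbb N^2$, define
$$\mathbf k(m):=(\mathbf k,\sigma^{m_1}(\mathbf k),\sigma^{m_2}(\mathbf k))\quad\text{and}\quad P(m):=\{f\in \mathbb F_{3r}\mid f(\mathbf k(m))\in N\}.$$
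For a branching subgroup, the three blocks of $\mathbf k(m)$ represent the root and the vertices $w^{m_1}$ and $w^{m_2}$. Since $\mathbf k(m)$ generates $K$, the subgroup $P(m)$ is prime.

We say that a $3r$-tuple $\mathbf x$, in an arbitrary group, \textit{carries} $m$ if $\Rel(\mathbf x)\le P(m)$. This is invariant under conjugation of $\mathbf x$. By Lemma \ref{lemma: products}, a product of pairwise commuting tuples carries $m$ if and only if one of its factors does.

Choose a word $\tau$ and an $r$-tuple of words $\varphi$ such that $\tau(\mathbf k)=t$ and $\varphi(\mathbf k)=\sigma(\mathbf k)$. We view $\varphi$ as a map on $r$-tuples, so that $\varphi(\sigma^j(\mathbf k))=\sigma^{j+1}(\mathbf k)$ for all $j\ge 0$. For $\delta\in\{-1,0,1\}^2$, put
$$\Phi_\delta(\mathbf x):=\big(\varphi(\mathbf x^0),\varphi^{1+\delta_1}(\mathbf x^1),\varphi^{1+\delta_2}(\mathbf x^2)\big),$$
where the exponents denote iteration. Whenever $m,m+\delta\in\mathbb N^2$, we have
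\begin{equation}
\label{equation: step}
\Phi_\delta(\mathbf k(m))=\sigma(\mathbf k(m+\delta)).
\end{equation}

\begin{lemma}
\label{lemma: step}
If $\mathbf x$ carries $m$ and $m+\delta\in\mathbb N^2$, then $\Phi_\delta(\mathbf x)$ carries $m+\delta$.
\end{lemma}
\begin{proof}
Suppose that $f(\Phi_\delta(\mathbf x))=1$. Then the word $f\circ\Phi_\delta$ lies in $\Rel(\mathbf x)\le P(m)$. By \eqref{equation: step}, this means that $\sigma(f(\mathbf k(m+\delta)))\in N$. Hence $f\in P(m+\delta)$ by (R1).
\end{proof}

For $\varepsilon\in\{0,1\}^2$, let $E_\varepsilon(\mathbf x)$ be the following system without coefficients. For $i=1,2$, it contains the equations
\begin{align*}
x^i_j&=x^0_j &&(1\le j\le r) &&\text{if }\varepsilon_i=0,\\
\big[x^i_j,(x^i_l)^{\tau(\mathbf x^0)}\big]&=1 &&(1\le j,l\le r) &&\text{if }\varepsilon_i=1.
\end{align*}
The second line is the commutation test for basal subgroups described in the introduction: it expresses that $t$ moves the vertex represented by $\mathbf x^i$.

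\begin{lemma}
\label{lemma: tests}
Let $m\in\mathbb N^2$. Then:
\begin{enumerate}[\normalfont(i)]
\item the tuple $\mathbf k(m)$ satisfies $E_{\varepsilon(m)}$;
\item if a tuple carries $m$ and satisfies $E_\varepsilon$, then $\varepsilon=\varepsilon(m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $m_i=0$, the equations in (i) for the index $i$ are trivial. If $m_i\ge1$, they follow from (R2), since $\sigma^{m_i}(K)\le\sigma(K)$.

Under the assumptions of (ii), the image of $\mathbf k(m)$ in $K/N$ satisfies $E_\varepsilon$. If $\varepsilon_i=1$ and $m_i=0$, this gives $[K,K]=[K,K^t]\le N$. If $\varepsilon_i=0$ and $m_i\ge 1$, it gives $K=\sigma(K)N$, and again $[K,K]\le N$ by (R2). Both cases are impossible, because $K/N$ is not abelian.
\end{proof}

\subsection{The systems $\Sigma_n$}

The unknowns of $\Sigma_n$ are $z_1,z_2,z_3$, a $3r$-tuple $\mathbf x_+$, and a $3r$-tuple $\mathbf x_{I,s}$ for each instruction $I$ of $\mathcal M$ and each $s\in\{\pm1,\pm2,\pm3\}$. We put $z_{-i}:=z_i^{-1}$. The coefficients are the entries of
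$$\mathbf c_n:=\sigma(\mathbf k(n,0))=(\varphi(\mathbf k),\varphi^{n+1}(\mathbf k),\varphi(\mathbf k)),$$
which can be computed from $n$ as words in $\mathbf k$.

To each state $q$ we attach two lists of tuples:
\begin{enumerate}[\normalfont(a)]
\item $\mathrm{In}(q)$ consists of the tuples $\Phi_\delta(\mathbf x_{I,s})^{z_s}$, for all $s$ and all instructions $I$ entering $q$, where $\delta$ is the vector in $I$, together with $\mathbf c_n$ if $q=q_0$;
\item $\mathrm{Out}(q)$ consists of the tuples $\mathbf x_{I,s}$, for all $s$ and all instructions $I$ leaving $q$, together with $\mathbf x_+$ if $q=q_+$.
\end{enumerate}
Note that $\mathrm{Out}(q_-)$ is empty. The system $\Sigma_n$ expresses the following:
\begin{enumerate}
\item[(S1)] $E_\varepsilon(\mathbf x_{I,s})$ holds for every instruction $I=(q,\varepsilon,\delta,q')$ and every $s$;
\item[(S2)] for each $q$, the members of $\mathrm{In}(q)$ commute pairwise, and so do the members of $\mathrm{Out}(q)$;
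\item[(S3)] for each $q$, the lists $\mathrm{In}(q)$ and $\mathrm{Out}(q)$ have the same product.
\end{enumerate}
This is a finite system of equations, and it depends on $n$ only through $\mathbf c_n$.

\begin{proposition}
\label{proposition: accept}
If $\mathcal M$ accepts $n$, then $\Sigma_n$ has a solution in $K$.
\end{proposition}
\begin{proof}
Let $(q_j,m^{(j)})$, for $0\le j\le L$, be the run on input $n$, and let $I_j$ be the instruction applied at time $j<L$. Take $g_i$, $s_j$ and $h_j$ from (R3) and put
$$\mathbf y_j:=\sigma^{j+1}(\mathbf k(m^{(j)}))^{h_j}.$$
These tuples commute pairwise and $\mathbf y_0=\mathbf c_n$. If $I_j=(q_j,\varepsilon,\delta,q_{j+1})$, then $\mathbf y_j$ satisfies $E_\varepsilon$ by Lemma \ref{lemma: tests}(i), and \eqref{equation: step} gives
\begin{equation}
\label{equation: next}
\Phi_\delta(\mathbf y_j)^{g_{s_j}}=\mathbf y_{j+1}.
\end{equation}

Set $z_i:=g_i$ and $\mathbf x_+:=\mathbf y_L$, and let $\mathbf x_{I,s}$ be the product of those $\mathbf y_j$, with $j<L$, for which $I_j=I$ and $s_j=s$. Then (S1) holds by \eqref{equation: words}. By \eqref{equation: words} and \eqref{equation: next}, the tuple $\Phi_\delta(\mathbf x_{I,s})^{z_s}$ is the product of the $\mathbf y_{j+1}$ over the same set of indices $j$.

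Consequently, in each of the lists $\mathrm{In}(q)$ and $\mathrm{Out}(q)$, the members are products of the $\mathbf y_j$ over disjoint sets of indices whose union is $\{j\mid q_j=q\}$. This yields (S2) and (S3).
\end{proof}

\begin{proposition}
\label{proposition: reject}
If $\mathcal M$ rejects $n$, then $\Sigma_n$ has no solution in any group containing $K$.
\end{proposition}
\begin{proof}
Suppose that there is a solution, and let $(q_j,m^{(j)})$, for $0\le j\le L$, be the run on input $n$. By (S2), (S3) and Lemma \ref{lemma: products}, if a member of $\mathrm{In}(q)$ carries some $m$, then so does a member of $\mathrm{Out}(q)$.

We show by induction on $j$ that a member of $\mathrm{In}(q_j)$ carries $m^{(j)}$. For $j=0$, the tuple $\mathbf c_n$ carries $(n,0)$ by (R1). Assume the claim for some $j<L$. Then some $\mathbf x_{I,s}$ with $I=(q_j,\varepsilon,\delta,q')$ carries $m^{(j)}$. By (S1) and Lemma \ref{lemma: tests}(ii), we have $\varepsilon=\varepsilon(m^{(j)})$. Thus $I$ is the instruction applied at time $j$, so $q'=q_{j+1}$ and $m^{(j)}+\delta=m^{(j+1)}$. By Lemma \ref{lemma: step}, the member $\Phi_\delta(\mathbf x_{I,s})^{z_s}$ of $\mathrm{In}(q_{j+1})$ carries $m^{(j+1)}$.

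Taking $j=L$, we conclude that a member of $\mathrm{Out}(q_-)$ carries $m^{(L)}$. This is a contradiction, as that list is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: systems}]
Let $S$ satisfy (i) and (ii). By Propositions \ref{proposition: accept} and \ref{proposition: reject}, it contains every accepted number and no rejected one. Hence it is not recursive, by $(*)$.

If $H$ is a finitely generated group containing $K$, then the set of $n$ for which $\Sigma_n$ has a solution in $H$ satisfies (i) and (ii). Writing $k_1,\dotsc,k_r$ as words in the generators of $H$ reduces membership in this set to the Diophantine problem in $H$, which is therefore undecidable.
\end{proof}

\begin{remark}
We may replace the occurrences of an unknown $x$ by distinct unknowns $x_1,\dotsc,x_l$ and add the equations $x_i=x_{i+1}$. Thus Theorem \ref{Theorem: systems} holds for systems in which each unknown occurs at most three times, to be compared with the two occurrences allowed in \cite{LMU}.
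\end{remark}

\section{Undecidability: one equation in one unknown}
\label{section: one unknown}

In this final section, we prove Theorem \ref{Theorem: one unknown} and Corollary \ref{Corollary: Grigorchuk}. The unknowns of $\Sigma_n$ will be stored as sections of a single automorphism, and its equations will be placed on disjoint subtrees.

\subsection{Two embeddings}

Let $K=\langle k_1,\dotsc,k_r\rangle\le\Aut T$ be branching. By Theorem \ref{Theorem: R}, we have the systems $\Sigma_n$ of Section \ref{section: systems}, which we now write as
$$R_j(x_1,\dotsc,x_p;\mathbf c_n)=1,\qquad 1\le j\le m.$$
The words $R_j$ do not depend on $n$, and neither do the choices below.

By Lemma \ref{lemma: branching}(iii), there are $b\in K$ and $v\in T$ such that the vertices $v^{b^i}$ are distinct for $1\le i\le\max\{p,mr\}$. Let $\ell$ be the level of $v$. Then
$$\iota(y_1,\dotsc,y_p):=\prod_{i=1}^p(v*y_i)^{b^i}$$
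defines a homomorphism $\iota:K^p\to K\cap \St(\ell)$, and
\begin{equation}
\label{equation: iota}
\big(b^i\iota(y_1,\dotsc,y_p)b^{-i}\big)|_v=y_i\qquad\text{for }1\le i\le p.
\end{equation}

Put $e:=|\Aut T:\St(\ell)|$. Again by Lemma \ref{lemma: branching}(iii), there are $a\in K$ and $u\in T$ such that the orbit of $u$ under $a$ has length at least $e$. For $k\in K$, define
\begin{equation}
\label{equation: Delta}
\Delta(k):=\big((u*k)a\big)^ea^{-e}=\prod_{i=0}^{e-1}a^i(u*k)a^{-i}.
\end{equation}
The factors on the right lie in the rigid stabilizers of distinct vertices of the same level. Hence $\Delta:K\to K$ is an injective homomorphism.

\subsection{The equation}

Let $A:=\iota(a,\dotsc,a)$. We define the following words in one unknown $z$, with coefficients in $K$:
\begin{align*}
X_i(z)&:=b^i(zA)^eA^{-e}b^{-i},\\
\rho_j(z)&:=R_j\big(X_1(z),\dotsc,X_p(z);\,v*\Delta(\mathbf c_n)\big),\\
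W_n(z)&:=\prod_{j=1}^m\prod_{l=1}^r\big[\rho_j(z),v*k_l\big]^{b^{(j-1)r+l}}.
\end{align*}
The endomorphism $k\mapsto v*\Delta(k)$ of $K$ is determined by the images of the generators. Therefore $W_n$ can be computed from $n$.

\begin{proposition}
\label{proposition: compression}
For every $n\ge 0$:
\begin{enumerate}[\normalfont(i)]
\item if $\Sigma_n$ has a solution in $K$, then so does $W_n(z)=1$;
\item if $W_n(z)=1$ has a solution in $\Aut T$, then $\Sigma_n$ has a solution in a group containing $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $z\in\Aut T$ be arbitrary. By the choice of $e$, each $X_i(z)$ lies in $\St(\ell)$, and hence so does each $\rho_j(z)$. It follows that
$$[\rho_j(z),v*k_l]=v*[\rho_j(z)|_v,k_l].$$
Thus the factors of $W_n(z)$ lie in the rigid stabilizers of distinct vertices of level $\ell$, and $W_n(z)=1$ if and only if every $\rho_j(z)|_v$ centralizes $K$. By Lemma \ref{lemma: branching}(i), this means that every $\rho_j(z)|_v$ is trivial. Since taking the section at $v$ is a homomorphism on $\St(\ell)$, we conclude that $W_n(z)=1$ if and only if
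\begin{equation}
\label{equation: sections}
R_j\big(X_1(z)|_v,\dotsc,X_p(z)|_v;\Delta(\mathbf c_n)\big)=1\qquad\text{for }1\le j\le m.
\end{equation}
This proves (ii), where we regard $K$ as a subgroup of $\Aut T$ via the embedding $\Delta$.

For (i), let $(x_1,\dotsc,x_p)\in K^p$ solve $\Sigma_n$ and put $z:=\iota(u*x_1,\dotsc,u*x_p)\in K$. By \eqref{equation: Delta}, we have
$$(zA)^eA^{-e}=\iota(\Delta(x_1),\dotsc,\Delta(x_p)).$$
Hence $X_i(z)|_v=\Delta(x_i)$ by \eqref{equation: iota}, and \eqref{equation: sections} holds because $\Delta$ is a homomorphism.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Theorem: one unknown}]
Let $S$ be the set of $n$ for which $W_n(z)=1$ has a solution in $G$. As $K\le G\le\Aut T$, Proposition \ref{proposition: compression} shows that $S$ satisfies conditions (i) and (ii) of Theorem \ref{Theorem: systems}. Hence $S$ is not recursive.
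\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary: Grigorchuk}]
We use the following facts; see \cite{BGS,GrigorchukJI}. The group $\mathcal G$ has a branching subgroup of index $16$, its word problem is decidable, its action on each level is computable, and every subgroup of finite index contains some $\St_{\mathcal G}(n):=\mathcal G\cap\St(n)$.

Part (i) is Theorem \ref{Theorem: one unknown} for $G=\mathcal G$. An equation has a solution in every finite quotient of $\mathcal G$ if and only if it has one in every $\mathcal G/\St_{\mathcal G}(n)$. By compactness, this holds if and only if it has a solution in the closure of $\mathcal G$ in $\Aut T$. Thus (ii) is Theorem \ref{Theorem: one unknown} for this closure.

Finally, the equations with a solution in $\mathcal G$ form a recursively enumerable set, and so do the equations with no solution in some $\mathcal G/\St_{\mathcal G}(n)$. These sets are disjoint. If every equation in one unknown belonged to one of them, then solvability in $\mathcal G$ would be decidable, contrary to (i). This proves (iii).
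\end{proof}

\end{document}
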